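# Leray's structure theorem for the compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider arbitrary finite-energy (Lions–Feireisl) weak solutions of the isentropic compressible Navier–Stokes equations with constant viscosities on the torus $\mathbb T^d$, $d=2,3$. The data may be large, contain vacuum and have unbounded density. For $\gamma>d/2$, we prove that every such solution becomes regular after a finite time. In particular, its density becomes bounded, and it converges exponentially to equilibrium in strong norms. For $d=2$, $\gamma>1$ and for $d=3$, $\gamma>3$, we prove that the solution is regular outside a closed set of times of Hausdorff dimension at most $\frac d2(1+\frac1\gamma)-1<1$.

## 1. Introduction

### 1.1 Results

On $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, $d\in\{2,3\}$, consider
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
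\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=Lu,\qquad P=\rho^\gamma. \tag{1.1}
$$
Here $L=\mu\Delta+(\lambda+\mu)\nabla\operatorname{div}$, with $\mu>0$ and $\nu:=\lambda+2\mu>0$. We write
$$
a(f,g)=\int \mu\nabla f:\nabla g+(\lambda+\mu)\operatorname{div}f\operatorname{div}g,\qquad a(f)=a(f,f)\simeq\|\nabla f\|_2^2 .
$$

As in [FNP], a **finite-energy weak solution** is a distributional solution of (1.1) on $(0,\infty)\times\mathbb T^d$, with $\rho\ge0$ and $u\in L^2_{loc}(0,\infty;H^1)$, that has two further properties.

- For each $b\in C^1[0,\infty)$ with $b'$ compactly supported,
$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0. \tag{1.2}
$$
- The energy is essentially bounded by a constant $E_0$, and
$$
\frac d{dt}\int\Big(\frac12\rho|u|^2+\frac P{\gamma-1}\Big)+a(u)\le0\quad\text{in }\mathcal D'(0,\infty). \tag{1.3}
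$$

The mass $\bar\rho=\int\rho$, assumed positive, and the mean velocity $\bar u=\bar\rho^{-1}\int\rho u$ are conserved. Put $\bar P=\bar\rho^\gamma$. By *the data* we mean only the numbers $d,\gamma,\mu,\nu,\bar\rho,E_0$.

Let $G=\nu\operatorname{div}u-P$ be the effective viscous flux. We call the solution **regular** on an open interval $I$ if, for every interval $J\Subset I$,
$$
\rho\in L^\infty(J\times\mathbb T^d),\qquad u\in L^\infty(J;W^{1,6}),\qquad G,\ \operatorname{curl}u\in L^\infty(J;H^1)\cap L^2(J;W^{1,6}). \tag{1.4}
$$
This is regularity of the type introduced by Hoff [Ho]. It gives $\operatorname{div}u,\operatorname{curl}u\in L^2(J;L^\infty)$, so $u$ is log-Lipschitz and particle paths are unique. One cannot ask for continuity of $\rho$, because density discontinuities can persist for all time [Ho, DM].

A time $t>0$ is **singular** if the solution is not regular on any neighbourhood of $t$. The singular times form a relatively closed set $\Sigma\subset(0,\infty)$.

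**Theorem A (eventual regularity and decay).** *Let $\gamma>d/2$. There are $T_*,C,c>0$, depending only on the data, such that every finite-energy weak solution is regular on $(T_*,\infty)$. Moreover, for a.e. $t>T_*$,*
$$
\|\rho(t)\|_\infty\le\bar\rho+Ce^{-ct},
$$
$$
\|\rho(t)-\bar\rho\|_2+\|u(t)-\bar u\|_{H^1}+\big\|(G+\bar P,\operatorname{curl}u)\big\|_{L^2(t,t+1;L^\infty)}\le Ce^{-ct}.
$$

**Theorem B (partial regularity).** *Let $d=2$ and $\gamma>1$, or $d=3$ and $\gamma>3$. For every finite-energy weak solution,*
$$
\dim_{\mathcal H}\Sigma\le\frac1\gamma\quad(d=2),\qquad\qquad \mathcal H^{\frac12+\frac3{2\gamma}}(\Sigma)=0\quad(d=3).
$$
*In particular, the density is locally bounded on an open set of times of full measure, even if the initial density is only in $L^\gamma$.*

The exponent $\frac d2(1+\frac1\gamma)-1$ is the one dictated by the exact scaling of (1.1),
$$
(\rho,u)\mapsto\big(r^{\frac2{\gamma+1}}\rho,\ r^{\frac{\gamma-1}{\gamma+1}}u\big)\big(r^{\frac{2\gamma}{\gamma+1}}t,\ rx\big).
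$$
The hypothesis of Theorem B says exactly that this exponent is less than $1$. As $\gamma\to\infty$, the exponent tends to the incompressible values $0$ and $1/2$. We do not prove uniqueness of weak solutions, and we do not treat boundaries.

### 1.2 Previous results

For incompressible flows, eventual regularity and the bound on singular times are the structure theorem of Leray [Le] and Scheffer [Sc]. To my knowledge, neither statement was known for finite-energy weak solutions of (1.1), for any $\gamma$.

*Weak solutions.* Existence is due to Lions [Li] and, for $\gamma>d/2$, to Feireisl, Novotný and Petzeltová [FNP]. Liu and Zhang [LZ] recently reached $\gamma>9/8$ in $\mathbb R^3$. The standard gain over the energy bound is Lions' estimate $\rho\in L^{\gamma+2\gamma/d-1}_{t,x}$.

*Solutions with bounded density.* Starting from bounded densities, such solutions were constructed

- for short times [De];
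- for small energy [Ho, HLX];
- in two dimensions for large bulk viscosity [DM], where uniqueness is now known [PV].

Global regularity for large data in two dimensions is known when the bulk viscosity grows with the density [VK, FJLL, FHL, LLY]. For constant viscosities it is open in two dimensions, and smooth solutions can implode in three [MRRS].

*Long-time behaviour.* In bounded domains, exponential decay of the *energy* of weak solutions was proved in [FZZ] assuming a density bound, and in [PS, KPX, SX] without it. Decay in stronger norms was proved in [ZZ, WYZ] for strong solutions whose density is *assumed* bounded for all time. Danchin and Wang [DW] removed that assumption for the solutions of [DM], which require $d=2$, $\rho_0\in L^\infty$, $u_0\in H^1$ and large $\nu$. Theorem A requires none of these four conditions.

### 1.3 Method

Leray's proof restarts the flow from a time at which $u\in H^1$ and applies weak–strong uniqueness. This is unavailable here, because the density at such a time may be rough and unbounded. We work directly on the weak solution.

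We truncate the pressure at a level $k$ and compare $u$ with a resolvent regularization of itself. This defines an *excess energy*. The part of the pressure above $k$ is damped at rate $k$. We show that a small excess improves by a factor of almost $\Theta^{-2}$ when $k$ is replaced by $\Theta k$, after a waiting time $O(1/k)$. These waiting times are summable, which gives an $\varepsilon$-regularity theorem (Proposition 4.1). A second iteration, in the spirit of [CKN], verifies its hypothesis from the dissipation alone.

We borrow density truncations and pressure test functions from [Li, FNP], the effective velocity from [Ho, Ha], relative energy from [FJN], and the quantity $\nu\log\rho+\Delta^{-1}\operatorname{div}(\rho u)$ from [Li, VK, De].

## 2. Preliminaries

By a Galilean transformation we assume $\bar u=0$. Constants $C,c$ depend only on the data and on the exponents fixed below. We write
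$$
\langle f,g\rangle=\int\rho f\cdot g,\qquad |f|_\rho^2=\langle f,f\rangle,\qquad D_t=\partial_t+u\cdot\nabla,\qquad \mathcal B=\nabla\Delta^{-1},\qquad V=\|\nabla u\|_2,
$$
where $\Delta^{-1}$ annihilates constants. A prime on a Lebesgue exponent denotes its conjugate. Differential inequalities are meant in distributions, so they can be integrated between almost every pair of times.

**Exponents.** If $d=3$, let $n=3$ and $p=q=\frac{12\gamma+3}{5\gamma}$. If $d=2$, let $n>2$ be any number sufficiently close to $2$, and let $p=2$, $q=n(1+\frac1{2\gamma})$. Set
$$
m=\frac{2n}{n-2},\qquad \kappa=\frac n2\Big(1+\frac1\gamma\Big)-1 .
$$
In both cases
$$
\gamma>\frac n2,\quad 2\le p<n,\quad 2<q<3,\quad 1+\kappa<p\le q,\quad \frac1p+\frac1q\Big(1+\frac1{2\gamma}\Big)=\frac12+\frac1n. \tag{2.1}
$$
Since $n\ge d$, the Sobolev and Bernstein inequalities hold on $\mathbb T^d$ with the exponents of dimension $n$. In particular $H^1\subset L^m$. As $\|\rho\|_\gamma\le C$ and $\bar\rho>0$,
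$$
|f|_\rho\le C\|f\|_{H^1},\qquad \|f\|_{W^{1,\sigma}}\le C\|\nabla f\|_\sigma+C\Big|\int\rho f\Big|\quad(\sigma\ge2). \tag{2.2}
$$
Thus $\|u\|_{H^1}\le CV$.

**Truncation.** Fix a smooth concave nondecreasing function $T$ with $T(x)=x$ on $[0,1]$ and $T=2$ on $[3,\infty)$. For $k\ge1$, define the following functions of $\rho$:
$$
P_k=kT(P/k),\qquad Q_k=P-P_k\ge0,\qquad R_k=\rho\,\partial_\rho P_k-P_k,\qquad H_k=\rho\int_0^\rho\frac{Q_k(r)}{r^2}\,dr .
$$
Then $|R_k|\le CP_k$, the function $P_k$ increases with $k$, and $P_k\ge k$ wherever $Q_k>0$. Put
$$
\mathcal T_k=\int H_k,\qquad S_k=\int_{\{P>k\}}P .
$$
The ratio $Q_k/P$ is nondecreasing in $\rho$, and it is at least $1/3$ when $P\ge3k$. Hence
$$
\mathcal T_k\le C\int Q_k\le CS_k,\qquad S_{4k}\le C\,\mathcal T_k. \tag{2.3}
$$
The field $z_k=\nu^{-1}\mathcal BP_k$ satisfies, using (1.2) for the second identity,
$$
a(z_k,\varphi)=\int P_k\operatorname{div}\varphi,\qquad \nu\,\partial_tz_k=-\mathcal B\operatorname{div}(P_ku)-\mathcal B(R_k\operatorname{div}u). \tag{2.4}
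$$

We shall often use a weighted Hölder inequality. If $\int PP_k^{\beta-1}\le k^\beta\omega$ for some $\beta\ge1$, then
$$
\int\rho|h|\le k^{1/\gamma}\sum_{l\in\{\gamma,\beta\gamma\}}\omega^{1/l}\|h\|_{l'}. \tag{2.5}
$$
To see this, estimate $\rho$ in $L^{\beta\gamma}$ on $\{P\le k\}$ and in $L^\gamma$ on $\{P>k\}$.

**Test fields.** Call a vector field $U$ *admissible* if, locally in time,
$$
U\in L^\infty W^{1,\sigma}\ \text{for all }\sigma<\infty,\qquad \operatorname{div}U\in L^\infty_{t,x},\qquad \partial_tU\in L^2L^m .
$$
By (1.2), $\mathcal Bb(\rho)$ is admissible whenever $b'$ has compact support. In particular, $z_k$ is admissible.

**Lemma 2.1.** *Let $U,\tilde U$ be admissible, and let $e=u-U$. Then*
$$
\frac d{dt}\langle u,U\rangle=\langle u,D_tU\rangle-a(u,U)+\int P\operatorname{div}U, \tag{2.6}
$$
$$
\frac d{dt}\langle U,\tilde U\rangle=\langle D_tU,\tilde U\rangle+\langle U,D_t\tilde U\rangle, \tag{2.7}
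$$
$$
\frac d{dt}\Big(\frac12|e|_\rho^2+\mathcal T_k\Big)\le-a(u,e)+\int P_k\operatorname{div}e-\int Q_k\operatorname{div}U-\langle e,D_tU\rangle. \tag{2.8}
$$

*Proof.* Since $\gamma>n/2$, we have $\rho u\in L^2L^{m'}$ and $\rho|u|^2\in L^1L^r$ for some $r>1$. Test (1.1) with space-time mollifications of the fields. The divergences of these mollifications converge boundedly almost everywhere, which handles $P\in L^\infty L^1$. The other terms converge by Hölder's inequality. This proves (2.6) and (2.7).

The function $b=\frac P{\gamma-1}-H_k$ is $C^1$, is affine for large $\rho$, and satisfies $\rho b'-b=P_k$. By (1.2) and conservation of mass, $\frac d{dt}\int b=-\int P_k\operatorname{div}u$. Subtracting this from (1.3) gives
$$
\frac d{dt}\Big(\frac12|u|_\rho^2+\mathcal T_k\Big)\le-a(u)+\int P_k\operatorname{div}u .
$$
Combining with (2.6) and (2.7) gives (2.8). ∎

For smooth time-independent $U$, the exceptional times in the integrated form of (2.8) can be chosen independently of $U$. Indeed, $\rho$ and $\rho u$ have weakly continuous representatives.

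## 3. The excess energy

Let $X_N$ be the space of vector-valued trigonometric polynomials with frequencies $|\xi|\le N$. Let $\Pi$ be the $L^2$ projection onto $X_N$; it is also orthogonal for $a$.

Given $k,N\ge1$ and a time $t$, let $\mathcal Jf\in X_N$ be the minimizer of $a(\varphi)+k|f-\varphi|_\rho^2$ over $\varphi\in X_N$. Equivalently,
$$
a(\mathcal Jf,\varphi)=k\langle f-\mathcal Jf,\varphi\rangle\qquad\text{for all }\varphi\in X_N. \tag{3.1}
$$
Taking $\varphi=\mathcal Jf$ gives
$$
2a(\mathcal Jf)+k|\mathcal Jf|_\rho^2+k|f-\mathcal Jf|_\rho^2=k|f|_\rho^2. \tag{3.2}
$$

We shall work in situations where, for some $\theta\le1$,
$$
k|f-\Pi f|_\rho^2\le\theta\,a(f)\qquad\text{for all }f\in H^1. \tag{3.3}
$$
Using $\Pi f$ as a competitor then gives
$$
a(\mathcal Jf)+k|f-\mathcal Jf|_\rho^2\le2a(f). \tag{3.4}
$$
To verify (3.3), note that $\rho\le k^{1/\gamma}$ on $\{P\le k\}$, while $k\|\rho\mathbf 1_{P>k}\|_{n/2}\le(k^\kappa S_k)^{2/n}$. Together with $H^1\subset L^m$, this shows:
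$$
\text{if }N=\Gamma k^{\frac12+\frac1{2\gamma}},\text{ then (3.3) holds with }\theta=C\Gamma^{-2}+C(k^\kappa S_k)^{2/n}. \tag{3.5}
$$

Now define
$$
v=\mathcal J(u-z_k),\qquad U=z_k+v,\qquad e=u-U,\qquad w=\mathcal Je,\qquad g=\partial_tz_k+u\cdot\nabla U .
$$
The **excess** and its **dissipation** are
$$
\mathcal E=\frac12|e|_\rho^2+\mathcal T_k,\qquad \mathcal D=a(e)+\frac k\nu\int Q_k .
$$
By (3.1),
$$
a(v,\varphi)=k\langle e,\varphi\rangle,\qquad a(w,\varphi)=k\langle e-w,\varphi\rangle\qquad(\varphi\in X_N). \tag{3.6}
$$
Taking $\varphi$ constant shows that $\int\rho e=\int\rho U=0$.

**Lemma 3.1 (evolution of the excess).** *We have*
$$
\frac{d\mathcal E}{dt}+a(e)+\int Q_k\operatorname{div}(U+w)\le k\langle w,e-\Pi e\rangle-\langle g,e-w\rangle-\langle e,u\cdot\nabla w\rangle. \tag{3.7}
$$

*Proof.* The coefficients of $v$ solve a finite linear system, which is uniformly positive definite by (2.2). By (2.6) and (2.7), its entries and right-hand side are locally $H^1$ in time. So $v\in H^1_{loc}(0,\infty;X_N)$, and $U$ is admissible.

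Since $u-z_k=e+v$, (2.4) and (2.8) give
$$
\frac{d\mathcal E}{dt}+a(e+v,e)+\int Q_k\operatorname{div}U\le-\langle e,v_t\rangle-\langle e,g\rangle. \tag{3.8}
$$
Differentiate the first identity in (3.6), using (2.6) and (2.7). For a.e. $t$ and all $\varphi\in X_N$,
$$
\frac1ka(v_t,\varphi)=\langle e,u\cdot\nabla\varphi\rangle-a(e+v,\varphi)+\int Q_k\operatorname{div}\varphi-\langle v_t+g,\varphi\rangle .
$$
Take $\varphi=w(t)$. By (3.6), the left side equals $\langle e-w,v_t\rangle$. Therefore
$$
\langle e,v_t\rangle=\langle e,u\cdot\nabla w\rangle-a(e+v,w)+\int Q_k\operatorname{div}w-\langle g,w\rangle .
$$
Insert this into (3.8). It remains to observe that, by (3.6),
$$
\begin{aligned}
a(e+v,e-w)&=a(e)-k\langle e-w,\Pi e\rangle+k\langle e,\Pi e\rangle-k\langle e,w\rangle\\
&=a(e)-k\langle w,e-\Pi e\rangle .
\end{aligned}
$$
This proves (3.7). ∎

**Lemma 3.2 (change of level).** *Let tildes denote the same objects for $\tilde k=\Theta k$ and $\tilde N\ge N$, where $\Theta\ge1$. Assume (3.3) at both levels, with $\theta\le1/\Theta$. Then*
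$$
\tilde{\mathcal E}\le C\Theta^{-2}\mathcal E+Ck^{-1}\mathcal D, \tag{3.9}
$$
$$
a(\tilde v-v)+\tilde k|\tilde e|_\rho^2\le C\tilde k\,\big(|e|_\rho^2+S_k\big). \tag{3.10}
$$

*Proof.* Put $\varphi=v-\tilde{\mathcal J}v\in X_{\tilde N}$ and $y=z_k-z_{\tilde k}$. Since $u-z_{\tilde k}=v+e+y$,
$$
\tilde v-v=-\varphi+\tilde{\mathcal J}e+\tilde{\mathcal J}y,\qquad \tilde e=\varphi+(1-\tilde{\mathcal J})e+(1-\tilde{\mathcal J})y .
$$
By (3.1), (3.6) and (3.3),
$$
\tilde k|\varphi|_\rho^2+a(\varphi)=a(v,\varphi)=k\langle e,\Pi\varphi\rangle\le|e|_\rho\big(k|\varphi|_\rho+\sqrt{\theta k\,a(\varphi)}\big).
$$
The Cauchy–Schwarz inequality then yields $\tilde k|\varphi|_\rho^2+a(\varphi)\le2k\Theta^{-1}|e|_\rho^2$.

Next, $0\le P_{\tilde k}-P_k\le\min(Q_k,2\tilde k)$, so $a(y)\le C\tilde k\int Q_k$. Also $\mathcal T_{\tilde k}\le C\int Q_k$. For (3.9), apply (3.4) to $e$ and to $y$. For (3.10), apply (3.2) to $e$ and (3.4) to $y$. ∎

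**Lemma 3.3 (products).** *Suppose that $\int PP_k^{q-1}\le k^q\omega$, and that $\|f\|_\sigma\le C_\sigma k\omega^{1/\sigma}$ for all $\sigma\in[q,\infty)$. Let $\Psi$ be one of $f\varphi$, $\mathcal B\operatorname{div}(f\varphi)$, $\mathcal B(f\operatorname{div}\varphi)$. Then, for $r\in\{2,p\}$,*
$$
|\Psi|_\rho\le Ck^{1+\frac1{2\gamma}}\,\omega^{\frac12+\frac1n-\frac1r}\,\|\varphi\|_{W^{1,r}} .
$$

*Proof.* By (2.5), $|\Psi|_\rho\le k^{1/(2\gamma)}\sum_l\omega^{1/(2l)}\|\Psi\|_{2l'}$, with $l\in\{\gamma,q\gamma\}$. Define $\sigma$ by
$$
\frac1\sigma=\frac12+\frac1n-\frac1r-\frac1{2l}.
$$
By (2.1), $q\le\sigma<\infty$. Moreover $\frac1\sigma+\frac1r<1$ and $\frac1{2l'}=\frac1\sigma+\frac1r-\frac1n$. The Hölder, Sobolev and Calderón–Zygmund inequalities give $\|\Psi\|_{2l'}\le C\|f\|_\sigma\|\varphi\|_{W^{1,r}}$ in all three cases. ∎

## 4. The ε-regularity theorem

Set
$$
Y_k(t)=\int\min\big(|P-\bar P|^2,\ k|P-\bar P|\big)+\inf_{\varphi\in H^1}\big(a(\varphi)+k|u-\varphi|_\rho^2\big).
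$$

**Proposition 4.1.** *Let $\gamma>d/2$. There are constants $\varepsilon,\tau_*,k_*>0$, depending only on the data and $n$, with the following property. Suppose that $k_0\ge k_*$ and*
$$
Y_{k_0}(t)\le\varepsilon k_0^{1-\kappa}\qquad\text{for a.e. }t\in(t_0,t^*),\quad t^*\le\infty .
$$
*Then the solution is regular on $I=(t_0+\tau_*/k_0,\,t^*)$. The norms in (1.4) are bounded in terms of the data, $n$, $k_0$, $|J|$ and a lower bound for $\operatorname{dist}(J,\partial I)$.*

The proof occupies this section and the next. Fix $s\in(q,3)$ so close to $3$ that $s^*=\frac{3s}{3-s}$ satisfies
$$
s^*\ge\frac{400\gamma}{\gamma-1},\qquad \frac1{\gamma s}+\frac1{s^*}<\frac13. \tag{4.1}
$$
Fix $\alpha\in(s-1,2)$. Then $\alpha>\kappa$ and $\alpha>1.97$.

We shall choose, in this order, $\Theta\ge4$ large, $\Gamma\ge1$ large, $\varepsilon$ small and $k_*$ large. Constants $C$ depend on none of these. Constants $C_\Theta$ may depend on $\Theta$, and constants $C_*$ on $\Theta$ and $\Gamma$. We require from the start that $k_*\ge4(\gamma-1)E_0$, so that $\bar P\le\int P\le k_0/4$.

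Define
$$
k_j=\Theta^jk_0,\qquad N_j=\Gamma k_j^{\frac12+\frac1{2\gamma}},\qquad A_j=C_1\varepsilon k_0^{-\kappa}\Theta^{-\alpha j},
$$
$$
t_{j+1}=t_j+\Theta^2/k_j,\qquad I_j=(t_j,t^*),\qquad I_{-1}=I_0,\qquad \tau_*=2\Theta^2 .
$$
The constant $C_1$ is fixed in Step 1. Note that $I\subset I_j$ and $k_j^\kappa A_j\le C_1\varepsilon$ for all $j$. A subscript $j$ refers to the objects of Section 3 for $(k_j,N_j)$, and we set $v_{-1}=0$.

**Claim.** For every $j\ge0$, we have $\mathcal E_j\le A_j$ a.e. on $I_j$.

### Step 1. The case $j=0$

On $\{P>k_0\}$, the integrand in $Y_{k_0}$ is at least $k_0P/4$. Hence
$$
k_0S_{k_0}+\|P_{k_0}-\bar P\|_2^2+a(z_{k_0})\le CY_{k_0}.
$$
By (3.5), inequality (3.3) holds at level $0$ with $\theta\le1$, provided $\Gamma$ is large and $\varepsilon$ is small. Use $\Pi(\varphi-z_{k_0})$ as a competitor for $v_0$, where $\varphi$ almost attains the infimum in $Y_{k_0}$. This gives
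$$
a(v_0)+k_0|e_0|_\rho^2\le CY_{k_0}.
$$
With (2.3), the claim for $j=0$ follows for a suitable $C_1\ge1$.

### Step 2. Rough bounds at level $j$

Let $j\ge0$, and assume the claim for all indices less than $j$. Throughout Steps 2 and 3 we work at a.e. time in $I_{j-1}$.

By (2.3) and Step 1,
$$
S_{k_i}\le C_\Theta A_i\qquad(0\le i\le j). \tag{4.2}
$$
So (3.3) holds at all these levels with
$$
\theta=C\Gamma^{-2}+C_\Theta\varepsilon^{2/n},
$$
which we arrange to be at most $1/\Theta$. By (3.10), (3.2) and Step 1,
$$
a(v_i-v_{i-1})+a(w_i)+k_i|e_i|_\rho^2\le C_\Theta k_iA_i\qquad(0\le i\le j). \tag{4.3}
$$
Since $N_i^n=\Gamma^nk_i^{1+\kappa}$, Bernstein's inequality gives
$$
\|\nabla(v_i-v_{i-1})\|_\infty+\|\nabla w_i\|_\infty\le C_*k_i(k_i^\kappa A_i)^{1/2}\le C_*\sqrt\varepsilon\,k_i. \tag{4.4}
$$
Summing over $i$ and taking $\varepsilon$ small, we obtain
$$
\|\nabla v_j\|_\infty+\|\nabla w_j\|_\infty\le k_j,\qquad \|\operatorname{div}(v_j+w_j)\|_\infty\le\frac{k_j}{4\nu}. \tag{4.5}
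$$

Now let $\sigma\in\{p,q,s\}$, so that $\sigma\ge2$ and $1+\kappa<\sigma<1+\alpha$. Interpolation between (4.3) and (4.4) gives
$$
\|\nabla(v_i-v_{i-1})\|_\sigma^\sigma+\|\nabla w_i\|_\sigma^\sigma\le C_\Theta k_i^{\sigma-1}A_i .
$$
The right side decreases geometrically in $i$.

For the pressure, split $\{P>k_0\}$ at the levels $k_1,\dots,k_j$ and use (4.2). On $\{P\le k_0\}$, use $\int_{P\le k_0}|P-\bar P|^\sigma\le k_0^{\sigma-2}Y_{k_0}$. This gives
$$
\int PP_{k_j}^{\sigma-1}\le C+C_\Theta\sum_{i\le j}k_i^{\sigma-1}A_i .
$$
Since $\sigma>1+\kappa$, we can choose $k_*$ so large that $k_0^{\sigma-1}A_0\ge1$. We conclude that, with $\omega_0=C_\Theta A_0/k_0$,
$$
\Big(\int PP_{k_j}^{\sigma-1}\Big)^{1/\sigma}+\|\nabla v_j\|_\sigma+\|\nabla w_j\|_\sigma+\|U_j\|_{W^{1,\sigma}}\le k_0\,\omega_0^{1/\sigma}. \tag{4.6}
$$
For the last term we used the Calderón–Zygmund inequality, (2.2) and $\int\rho U_j=0$.

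### Step 3. The differential inequality at level $j$

We drop the index $j$, except on $A_j$, and put $\omega=(k_0/k)^q\omega_0$. By (4.5), (4.6), interpolation and the Calderón–Zygmund inequality, Lemma 3.3 applies with $f=P_k$, $R_k$, $\nabla U$ or $\nabla w$.

By (2.4), both $g$ and $u\cdot\nabla w$ are sums of expressions covered by that lemma, with $\varphi=u=e+U$. We use $r=2$ for $e$ and $r=p$ for $U$. For $e$, the resulting factor is
$$
k^{1+\frac1{2\gamma}}\omega^{\frac1n}=\sqrt k\,(k^{1+\kappa}\omega)^{\frac1n}\le\sqrt k\,(k_0^{1+\kappa}\omega_0)^{\frac1n}\le C_\Theta\varepsilon^{\frac1n}\sqrt k .
$$
For $U$, the last identity in (2.1) gives
$$
k^{1+\frac1{2\gamma}}\omega^{\frac12+\frac1n-\frac1p}\cdot k_0\omega_0^{\frac1p}
=k_0^{2+\frac1{2\gamma}}\omega_0^{\frac12+\frac1n}
\le C_\Theta\varepsilon^{\frac1n}k_0\sqrt{A_0}\le C_\Theta\varepsilon^{\frac1n}k\sqrt{A_j},
$$
where the last step uses $\alpha<2$. Therefore
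$$
|g|_\rho+|u\cdot\nabla w|_\rho\le C_\Theta\varepsilon^{1/n}\big(\sqrt{k\,a(e)}+k\sqrt{A_j}\big).
$$

On $\{Q_k>0\}$, (4.5) gives the damping
$$
\operatorname{div}(U+w)=\frac1\nu\Big(P_k-\int P_k\Big)+\operatorname{div}(v+w)\ge\frac k{2\nu}.
$$
By (3.2), $|w|_\rho$ and $|e-w|_\rho$ are at most $|e|_\rho$. So (3.7) and (3.3) imply
$$
\frac{d\mathcal E}{dt}+a(e)+\frac k{2\nu}\int Q_k\le|e|_\rho\sqrt{\theta k\,a(e)}+C_\Theta\varepsilon^{1/n}|e|_\rho\big(\sqrt{k\,a(e)}+k\sqrt{A_j}\big).
$$
Apply Young's inequality and (4.3). For $\Gamma$ large and then $\varepsilon$ small,
$$
\frac{d\mathcal E_j}{dt}+\frac12\mathcal D_j\le C_\Theta(\theta+\varepsilon^{1/n})k_jA_j\le\frac12\Theta^{-3}k_jA_j\qquad\text{on }I_{j-1}. \tag{4.7}
$$

### Step 4. Closing the induction

Let $j\ge1$ and $\tau=\Theta^2/k_{j-1}=\Theta^3/k_j$. For $t\in I_j$, the interval $(t-\tau,t)$ lies in $I_{j-1}$. For a.e. such $t$, the claim and (4.7) at level $j-1$ give
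$$
\int_{t-\tau}^t\mathcal D_{j-1}\le3A_{j-1}.
$$
Averaging (3.9), we get
$$
\frac1\tau\int_{t-\tau}^t\mathcal E_j\le C\Theta^{-2}A_{j-1}=C\Theta^{\alpha-2}A_j .
$$
This $C$ is independent of $\Theta$, so we fix $\Theta$ with $C\Theta^{\alpha-2}\le\frac12$. Now (4.7) at level $j$ gives
$$
\mathcal E_j(t)\le\tfrac12A_j+\tfrac12\Theta^{-3}k_j\tau A_j=A_j .
$$
The claim is proved.

### Step 5. The limit $j\to\infty$

By (4.6) and monotone convergence, $P\in L^\infty(I;L^s)$. Put
$$
z=\nu^{-1}\mathcal BP,\qquad v_\infty=u-z .
$$
By (4.7), $\int_Ja(e_j)\le2A_j+|J|k_jA_j\to0$ for bounded intervals $J\subset I$. Hence $v_j\to v_\infty$ in $L^2_{loc}(I;H^1)$.

Let $\sigma_0=60/19>3$. We have $N_i\le\Gamma k_i^{5/6}$ if $d=3$, and $N_i\le\Gamma k_i$ if $d=2$. By Bernstein's inequality and (4.3),
$$
\|\nabla(v_i-v_{i-1})\|_{\sigma_0}\le C_\Theta N_i^{11d/60}(k_iA_i)^{1/2}\le C_*k_i^{11/24}(k_iA_i)^{1/2}.
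$$
This is summable, because $(\alpha-1)/2>11/24$. Using (2.2) to control the means, we obtain
$$
P\in L^\infty(I;L^s),\qquad u\in L^\infty(I;W^{1,s}),\qquad v_\infty\in L^\infty(I;W^{1,\sigma_0}). \tag{4.8}
$$
Note that $W^{1,s}\subset L^{s^*}$ and $W^{1,\sigma_0}\subset C^{1/20}$.

## 5. End of the proof of Proposition 4.1

In this section, constants may also depend on the bounds in (4.8) and on the time cutoffs used.

### 5.1 The density is bounded

Let $\psi=\Delta^{-1}\operatorname{div}(\rho u)$. By (4.1) and (4.8), $\rho u\in L^\infty L^r$ for some $r>3$, so $\psi$ is bounded. Write $\mathcal R_{ij}=\partial_i\partial_j\Delta^{-1}$. Applying $\Delta^{-1}\operatorname{div}$ to the momentum equation shows that $\psi_t\in L^\infty L^2$ and
$$
D_t\psi=\nu\operatorname{div}u-P+F,\qquad F=u_i\mathcal R_{ij}(\rho u_j)-\mathcal R_{ij}(\rho u_iu_j)+\int P .
$$

Put $\xi=\rho\exp(\psi/\nu)$, which is comparable to $\rho$. Let $b\in C^1$ with $b(x)$ and $xb'(x)$ bounded, and let $\chi(t)>0$ be absolutely continuous. Then
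$$
\frac d{dt}\int\rho\,b(\chi\xi)=\int\rho\,\chi\xi\,b'(\chi\xi)\Big(\frac{\chi'}\chi+\frac{F-P}\nu\Big). \tag{5.1}
$$
To justify this, mollify the continuity equation in space. Since $\rho,\nabla u\in L^2_{t,x}$ locally, the commutator tends to $0$ in $L^1$ [DL, Lemma II.1]. The function $\rho\,b(\chi\rho\exp(\psi/\nu))$ has bounded derivative in $\rho$, so the chain rule passes to the limit.

**Higher integrability.** Let $c_0=(1-1/\gamma)/200$. Suppose that $P\in L^\sigma_{loc}(I\times\mathbb T^d)$ with $2\le\sigma\le100$, and put $r=\sigma+c_0$. By (4.1),
$$
\frac1{\gamma\sigma}+\frac2{s^*}\le\frac1\sigma-c_0\le\frac1r,
$$
so $F\in L^r_{loc}$.

For $K>1$, let $h_K(x)=(\min(x,K)-1)_+^{\gamma(r-1)}$. Use (5.1) with $\chi=1$, $b(0)=0$ and $b'(x)=h_K(x)/x^2$. Then
$$
\rho\xi b'(\xi)\simeq h_K(\xi),\qquad \rho\,b(\xi)\le CP^{r-1}\in L^1_{loc},\qquad h_K(\xi)^{r'}\le CP\,h_K(\xi).
$$
For a time cutoff $\zeta\ge0$, it follows that
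$$
\iint\zeta P\,h_K(\xi)\le C+C\iint\zeta|F|\,h_K(\xi).
$$
Young's inequality bounds the left side independently of $K$. Letting $K\to\infty$ gives $P\in L^r_{loc}$. After finitely many steps, $P\in L^{100}_{loc}$.

**The pointwise bound.** Locally in time we now have $u=z+v_\infty\in L^{100}C^{1/20}$ and $\rho u\in L^{100}L^{80}$. The kernel bound for $\mathcal R_{ij}$ gives
$$
|F(x)|\le C+C\|u\|_{C^{1/20}}\int|x-y|^{\frac1{20}-d}|\rho u|(y)\,dy\le C+C\|u\|_{C^{1/20}}\|\rho u\|_{80}.
$$
Hence $F\in L^1_{loc}(I;L^\infty)$.

Fix $t'\in I$. Choose $b$ nondecreasing, vanishing exactly on $[0,1]$, and constant on $[2,\infty)$. For $t>t'$ put
$$
\chi(t)=\big(c_1(t-t')\big)^{1/\gamma}\exp\Big(-\frac1\nu\int_{t'}^t\|F\|_\infty\Big).
$$
If $c_1$ is small in terms of $\|\psi\|_\infty$, then $\chi\xi\ge1$ implies $P/\nu\ge1/(\gamma(t-t'))$. The right side of (5.1) is therefore nonpositive. Also $\int\rho\,b(\chi\xi)\le C\chi\int\rho^2\to0$ as $t\downarrow t'$.

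It follows that $\chi\xi\le1$ for $t>t'$. Thus $\rho$ is bounded locally in $I$.

### 5.2 The flux and the vorticity

Work on an interval $J\Subset I$. There $\rho$ is bounded, and by (4.8) so are $\|u\|_\infty$ and $\|\nabla u\|_3$.

Apply Section 3 again, now with $N=k$ and with $k$ so large that $P_k=P$. Then $z_k=z$, $Q_k=0$, and (3.3) holds with $\theta=C/k$. By (3.4),
$$
a(v)+k|e|_\rho^2\le2a(v_\infty)\le C,\qquad a(w)\le2a(e).
$$
In particular $\|g\|_2\le C$.

In (3.8), use $k\langle e,v_t\rangle=\frac12\frac d{dt}a(v)$ and
$$
a(v,e)=k\langle e,\Pi e\rangle\ge k|e|_\rho^2-C|e|_\rho\,a(e)^{1/2}.
$$
For large $k$, this gives $\frac d{dt}\big(a(v)+k|e|_\rho^2\big)+k^2|e|_\rho^2\le C$. Hence
$$
\int_Jk^2|e|_\rho^2\,dt\le C. \tag{5.2}
$$

Next we bound $\nabla g$, where $g=D_tz+u\cdot\nabla v$. By (3.6), $Lv=-k\Pi(\rho e)$, so $\|\nabla^2v\|_2\le Ck|e|_\rho$. By (1.2), in distributions,
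$$
\operatorname{div}D_tz=\partial_iu_j\,\partial_jz_i-\frac\gamma\nu P\operatorname{div}u+\frac{\gamma-1}\nu\int P\operatorname{div}u .
$$
Since $z$ is a gradient, $\operatorname{curl}D_tz$ is bilinear in $\nabla u$ and $\nabla z$. Thus $\|\nabla D_tz\|_2\le C$, and
$$
\|\nabla g\|_2\le C+\|\nabla u\|_3\|\nabla v\|_6+\|u\|_\infty\|\nabla^2v\|_2\le C(1+k|e|_\rho).
$$
By (3.6) and (3.3),
$$
|\langle g,e-w\rangle|\le k^{-1}|a(w,\Pi g)|+|g-\Pi g|_\rho|e|_\rho\le Ck^{-1}\|\nabla g\|_2\big(a(e)^{1/2}+|e|_\rho\big).
$$
The other two terms on the right of (3.7) are at most $C|e|_\rho\,a(e)^{1/2}$. Consequently
$$
\frac d{dt}\big(k^2|e|_\rho^2\big)+k^2a(e)\le C\big(1+k^2|e|_\rho^2\big).
$$

Combine this with (5.2) and (2.2). On compact subintervals of $J$, the field $k\sqrt\rho\,e$ is bounded in $L^\infty L^2$ and $ke$ is bounded in $L^2H^1$, uniformly in $k$. Letting $k\to\infty$ in $L(v_\infty-e)=-\Pi(k\rho e)$ and using elliptic regularity, we obtain, locally in $I$,
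$$
v_\infty\in L^\infty H^2\cap L^2W^{2,6}. \tag{5.3}
$$
Since $u=z+v_\infty$, $G=\nu\operatorname{div}v_\infty-\int P$ and $\operatorname{curl}u=\operatorname{curl}v_\infty$, this gives (1.4). All the estimates are invariant under time translation, which gives the stated uniformity. Proposition 4.1 is proved. ∎

## 6. Proof of Theorem A

Let
$$
E=\frac12|u|_\rho^2+\int H,\qquad H=\frac{\rho^\gamma-\bar\rho^\gamma-\gamma\bar\rho^{\gamma-1}(\rho-\bar\rho)}{\gamma-1}\simeq\min\big(|P-\bar P|^2,|P-\bar P|\big).
$$
By (1.3), $\frac{dE}{dt}+a(u)\le0$. The next lemma is the periodic analogue of the energy decay in [PS, SX]. We include a short proof.

**Lemma 6.1.** *For a.e. $t>0$, we have $E(t)\le Ce^{-ct}$.*

*Proof.* Fix $k\ge2$, depending only on the data, so large that $\int P\le k/2$ and $\int_{P>k}\rho\le\bar\rho/2$. Let $\pi(t)=\int P_k$. By Jensen's inequality, $(\bar\rho/2)^\gamma\le\pi\le k/2$. Hence
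$$
\nu\int P\operatorname{div}z_k=\int(P-\pi)(P_k-\pi)\ge\Xi:=\int\min\big(|P-\pi|^2,|P-\pi|\big).
$$
We have $|\rho-\pi^{1/\gamma}|\le C|P-\pi|$ and $\Xi\le C$. Integration gives $|\bar\rho-\pi^{1/\gamma}|\le C\Xi^{1/2}$, and therefore $\int H\le C\Xi$.

Next, $\|z_k\|_{H^1}\le C\|P_k-\bar P\|_2\le CE^{1/2}$. Thus
$$
|\langle u,z_k\rangle|\le CE,\qquad |a(u,z_k)|\le CVE^{1/2}.
$$
By (2.4), $\|D_tz_k\|_\sigma\le C_\sigma V$ for $\sigma<m$. Since $\frac1\gamma+\frac2m<1$, this gives $|\langle u,D_tz_k\rangle|\le CV^2$.

Using also $|u|_\rho\le CV$, we get from (2.6)
$$
\frac d{dt}\langle u,z_k\rangle\ge cE-CV^2 .
$$
For a small fixed $\eta>0$, the function $E-\eta\langle u,z_k\rangle$ is therefore comparable to $E$, and its derivative is at most $-c\eta E$. ∎

Taking $\varphi=0$ in the definition of $Y_k$ gives $Y_{k_*}\le Ck_*E$. So Proposition 4.1 applies with $k_0=k_*$ on $(t_0,\infty)$, where $t_0$ depends only on the data. Put $T_*=t_0+\tau_*/k_*+1$. The bounds (1.4) and (5.3) then hold uniformly on all unit intervals after $T_*$.

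For $t>T_*$ the density is bounded, so
$$
\|\rho-\bar\rho\|_2+\|z\|_{H^1}\le CE^{1/2},\qquad \bar\rho\|u\|_2\le\|\rho u\|_2+\|\rho-\bar\rho\|_2\|u\|_\infty\le CE^{1/2}.
$$
Thus $\|v_\infty\|_2$ decays exponentially. By interpolation with (5.3), so do $\|v_\infty(t)\|_{H^1}$ and $\|\nabla v_\infty\|_{L^2(t,t+1;L^\infty)}$. This proves the second estimate of Theorem A.

For the first estimate, let $y\ge0$ solve
$$
\nu y'=-\gamma\bar Py+\|G+\bar P\|_\infty,\qquad y(T_*)=\log\big(\|\rho\|_{L^\infty((T_*,\infty)\times\mathbb T^d)}/\bar\rho\big).
$$
Then $y\le Ce^{-ct}$. Where $\rho\ge\bar\rho\exp y$, we have
$$
\nu\operatorname{div}u=(G+\bar P)+(P-\bar P)\ge-\nu y' .
$$
With $b$ as at the end of Section 5.1, (1.2) shows that $\int\rho\,b\big(\rho\exp(-y)/\bar\rho\big)$ is nonincreasing. It vanishes at $T_*$, so $\rho\le\bar\rho\exp y$ afterwards. Theorem A is proved. ∎

## 7. Proof of Theorem B

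Under the hypotheses of Theorem B we have $\kappa<1$. Fix $t_1>0$, and write
$$
J_h=(t_1-h,t_1+h),\qquad W_k=\int PP_k .
$$
The next lemma shows that a large pressure cannot persist where the dissipation is small.

**Lemma 7.1.** *Let $k,M\ge1$, $0<\ell\le1/M$, $\Lambda>0$, and suppose that $h:=\ell^{n/2}/(M\Lambda)<t_1/2$. Assume*
$$
W_k\le k^2\ell^n\ \text{ a.e. on }J_{2h},\qquad \int_{J_{2h}}V^2\le h\Lambda^2 .
$$
*Then there is a time-independent field $\varphi$ with $\|\nabla\varphi\|_2\le C\Lambda$ such that, a.e. on $J_h$,*
$$
|u-\varphi|_\rho^2+\mathcal T_k\le CZ,\qquad Z:=\frac{k\ell^n}M+\Lambda\ell^{n/2}+M^2k^{1/\gamma}\ell^2\Lambda^2 .
$$

*Proof.* On $J_{2h}$, inequality (2.5) holds with $\beta=2$ and $\omega=\ell^n$. We also have
$$
\|P_k\|_2\le k\ell^{n/2},\qquad S_k\le k\ell^n,\qquad |\{P>k/2\}|\le4\ell^n .
$$
Let $\eta_r$, $0<r\le1$, be a standard nonnegative radial mollifier supported in $|x|<r/2$.

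**Step 1. A good time.** Let $b=b(\rho)\in[0,1]$ be a fixed smooth function of $P/k$, equal to $0$ for $P\le k/2$ and to $1$ for $P\ge k$. With $r=M\ell$, define the admissible field
$$
\Phi=\mathcal B(b-\eta_r*b)=K*b,\qquad K(x)=\frac{x}{|\mathbb S^{d-1}||x|^d}\int_{|y|>|x|}\eta_r(y)\,dy .
$$
The kernel $K$ is supported in $|x|\le r/2$. Hence
$$
\|K\|_l\le Cr^{1-n/l'}\le CM\ell^{1-n/l'}\qquad\text{whenever }l'>n .
$$
We claim that, for $1<\sigma<m$,
$$
\|\Phi\|_\sigma\le CM\ell^{1+n/\sigma},\qquad \|D_t\Phi\|_\sigma\le CMV\ell^{1-n/2+n/\sigma}. \tag{7.1}
$$
The first bound is Young's inequality. For the second, write
$$
D_t\Phi=u\cdot\nabla\Phi-K*\operatorname{div}(bu)-K*\big((\rho b'-b)\operatorname{div}u\big).
$$
For the first two terms, use $\|u\|_m\le CV$, the identity $n/m=n/2-1$, and the Calderón–Zygmund inequality. The latter gives in particular $\|\nabla\Phi\|_l\le C\ell^{n/l}$ for $1<l<\infty$.

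For the last term, let $\sigma_1=\min(\sigma,2)$. Then
$$
\|(\rho b'-b)\operatorname{div}u\|_{\sigma_1}\le CV\ell^{n/\sigma_1-n/2}.
$$
Apply Young's inequality with $1/l'=1/\sigma_1-1/\sigma<1/n$. This proves (7.1).

Now use (2.5) and (7.1) with $\frac1\sigma=1-\frac1l-\frac1m$, for $l\in\{\gamma,2\gamma\}$. Here $\sigma<m$ because $\gamma>n/2$. We obtain
$$
|\langle u,D_t\Phi\rangle|\le CMk^{1/\gamma}\ell^2V^2,\qquad h^{-1}|\langle u,\Phi\rangle|\le CM^2k^{1/\gamma}\ell^2\Lambda V .
$$
Also $|a(u,\Phi)|\le CV\ell^{n/2}$. Finally, $\|\eta_r*b\|_\infty\le CM^{-n}$ and $\|\eta_r*b\|_2\le CM^{-n/2}\ell^{n/2}$, so
$$
\int P\operatorname{div}\Phi=\int P\,(b-\eta_r*b)\ge S_k-Ck\ell^n/M .
$$

Integrate (2.6) against a time cutoff supported in $(t_1-2h,t_1-h)$ and equal to $1$ on the middle third $J'$ of that interval. This gives $\int_{J'}S_k\le ChZ$. By Chebyshev's inequality and (2.3), a set of times $t'\in J'$ of positive measure satisfies
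$$
\mathcal T_k(t')\le CZ,\qquad V(t')\le C\Lambda .
$$
Fix such a $t'$ outside the exceptional set for (2.8).

**Step 2. Propagation.** Let $\varphi=\eta_\ell*u(t')$. By interpolation,
$$
\|\nabla\varphi\|_\sigma\le C\Lambda\ell^{n/\sigma-n/2}\quad(2\le\sigma\le\infty),\qquad
\|u(t')-\varphi\|_\sigma\le C\Lambda\ell^{1+n/\sigma-n/2}\quad(2\le\sigma\le m).
$$
With (2.5) and $\|u\|_m\le CV$, these bounds give
$$
|u-\varphi|_\rho^2(t')\le Ck^{1/\gamma}\ell^2\Lambda^2\le CZ,\qquad |u\cdot\nabla\varphi|_\rho\le Ck^{1/(2\gamma)}\ell^{1-n/2}\Lambda V .
$$
Since $\int_{J_{2h}}V\le2h\Lambda$, it follows that $\int_{J_{2h}}|u\cdot\nabla\varphi|_\rho\le CZ^{1/2}$.

Apply (2.8) with $U=\varphi$. The first three terms on its right side are at most
$$
C\Lambda V+Ck\ell^{n/2}(V+\Lambda),
$$
whose integral over $J_{2h}$ is at most $CZ$. Let $X$ be the essential supremum of $\frac12|u-\varphi|_\rho^2+\mathcal T_k$ over $(t',t_1+h)$. It is finite, and we have shown that $X\le CZ+C(XZ)^{1/2}$. Hence $X\le CZ$. ∎

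**Proposition 7.2.** *Let $\kappa<1$. There is $\delta>0$, depending only on the data and $n$, such that $t_1\notin\Sigma$ whenever*
$$
\limsup_{h\to0}\ h^{-\kappa}\int_{t_1-h}^{t_1+h}\|\nabla u\|_2^2\,dt<\frac{\delta^2}2 .
$$

*Proof.* Let $\delta<1$. By hypothesis there is $h_0\in(0,t_1/2)$ such that $\int_{J_{2h}}V^2\le\delta^2h^\kappa$ for all $h\le h_0$.

To a pair $(k,y)$ with $k\ge1$ and $y\ge\sqrt\delta$, associate
$$
\ell^n=yk^{-1-\kappa},\qquad \Lambda^2=\delta^2k^{1-\kappa},\qquad M=\delta^{-1/2},\qquad h=\frac{\ell^{n/2}}{M\Lambda}=\frac1k\sqrt{\frac y\delta}.
$$
Call the pair *good* if $h\le h_0$, $\ell\le1/M$, and $W_k\le yk^{1-\kappa}$ a.e. on $J_{2h}$.

For a good pair, $hk\ge\delta^{-1/4}\ge1$. Hence $\delta^2h^\kappa\le h\Lambda^2$, and Lemma 7.1 applies. Since $y\ge\sqrt\delta$,
$$
k^\kappa Z=\sqrt\delta\,y+\delta\,y^{1/2}+\delta\,y^{2/n}\le3\sqrt\delta\,y. \tag{7.2}
$$

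For $B\ge2$, split the integral defining $W_{Bk}$ at $P=4k$ and use (2.3). This gives $W_{Bk}\le4W_k+CBk\,\mathcal T_k$. So, a.e. on $J_h$,
$$
W_{Bk}\le\big(4B^{\kappa-1}+CB^\kappa\sqrt\delta\big)\,y\,(Bk)^{1-\kappa}\le\frac y2\,(Bk)^{1-\kappa},
$$
if we fix $B$ large and then take $\delta$ small. Passing from $(k,y)$ to $(Bk,y/2)$ decreases $\ell$ and at least halves $h$. Therefore, if $(k,y)$ is good and $y\ge2\sqrt\delta$, then $(Bk,y/2)$ is good.

The energy bound gives $W_k\le C_2k$. The pair $(k,C_2k^\kappa)$ is therefore good for all large $k$, because its $\ell$ and $h$ tend to $0$. After finitely many steps we reach a good pair with $y<2\sqrt\delta$ and with $k$ as large as we like.

For this pair, Lemma 7.1 and (7.2) give, a.e. on $J_h$,
$$
Y_k\le\bar P^2+W_k+C\Lambda^2+CkZ\le\bar P^2+C\sqrt\delta\,k^{1-\kappa}\le\varepsilon k^{1-\kappa},
$$
provided $\delta$ is small and $k\ge k_*$ is large. We also require $\delta^{-1/4}>\tau_*$, so that $h>\tau_*/k$. By Proposition 4.1, the solution is regular on $(t_1-h+\tau_*/k,\ t_1+h)$, and this interval contains $t_1$. ∎

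If $f\in L^1_{loc}(\mathbb R)$ and $0\le\kappa<1$, the set of $t$ with
$$
\limsup_{h\to0}h^{-\kappa}\int_{t-h}^{t+h}|f|>0
$$
has zero $\mathcal H^\kappa$ measure [EG, §2.4.3]. Taking $f=V^2$ gives $\mathcal H^\kappa(\Sigma)=0$.

If $d=3$, then $\kappa=\frac12+\frac3{2\gamma}$. If $d=2$, then $\kappa\downarrow1/\gamma$ as $n\downarrow2$. This proves Theorem B. ∎

## References

[CKN] L. Caffarelli, R. Kohn, L. Nirenberg, Partial regularity of suitable weak solutions of the Navier–Stokes equations, *Comm. Pure Appl. Math.* 35 (1982).

[De] B. Desjardins, Regularity of weak solutions of the compressible isentropic Navier–Stokes equations, *Comm. Partial Differential Equations* 22 (1997).

[DL] R. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, *Invent. Math.* 98 (1989).

[DM] R. Danchin, P. B. Mucha, Compressible Navier–Stokes equations with ripped density, *Comm. Pure Appl. Math.* 76 (2023).

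[DW] R. Danchin, S. Wang, Exponential decay results for compressible viscous flows with vacuum, arXiv preprint, November 2023.

[EG] L. C. Evans, R. Gariepy, *Measure Theory and Fine Properties of Functions*, CRC Press, 1992.

[FHL] J. Fan, X. Huang, M. Lei, Global strong solvability of the two-dimensional compressible Navier–Stokes equations for large initial data, arXiv:2611.29893.

[FJLL] X. Fan, S. Jiang, J. Li, B. Lü, Global strong solutions and large-time behavior for the two-dimensional compressible flow with general bulk viscosity, arXiv:2611.20577.

[FJN] E. Feireisl, B. J. Jin, A. Novotný, Relative entropies, suitable weak solutions, and weak-strong uniqueness for the compressible Navier–Stokes system, *J. Math. Fluid Mech.* 14 (2012).

[FNP] E. Feireisl, A. Novotný, H. Petzeltová, On the existence of globally defined weak solutions to the Navier–Stokes equations, *J. Math. Fluid Mech.* 3 (2001).

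[FZZ] D. Fang, R. Zi, T. Zhang, Decay estimates for isentropic compressible Navier–Stokes equations in bounded domain, arXiv:1104.2516.

[Ha] B. Haspot, Regularity of weak solutions of the compressible barotropic Navier–Stokes equations, arXiv:1111.2464.

[HLX] X. Huang, J. Li, Z. Xin, Global well-posedness of classical solutions with large oscillations and vacuum to the three-dimensional isentropic compressible Navier–Stokes equations, *Comm. Pure Appl. Math.* 65 (2012).

[Ho] D. Hoff, Global solutions of the Navier–Stokes equations for multidimensional compressible flow with discontinuous initial data, *J. Differential Equations* 120 (1995).

[KPX] L. Kang, Y. Peng, C. Xiong, Nonlinearly exponential stability for Lions–Feireisl's weak solutions to the barotropic compressible Navier–Stokes equations with large potential external forces, arXiv:2506.23807.

[Le] J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, *Acta Math.* 63 (1934).

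[Li] P.-L. Lions, *Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models*, Oxford University Press, 1998.

[LLY] Q. Li, Z. Liang, Z. Ye, Global large-data strong solutions to the 2D barotropic compressible Navier–Stokes equations with linear bulk viscosity, arXiv:2611.29247.

[LZ] Y. Liu, P. Zhang, Compactness from fractional momentum bounds and weak solutions of the compressible Navier–Stokes equations, arXiv:2611.27830.

[MRRS] F. Merle, P. Raphaël, I. Rodnianski, J. Szeftel, On the implosion of a compressible fluid II: Singularity formation, *Ann. of Math.* 196 (2022).

[PS] Y.-F. Peng, X. Shi, Exponential decay for Lions–Feireisl's weak solutions to the barotropic compressible Navier–Stokes equations in 3D bounded domains, arXiv:1805.06352.

[PV] L. Pescatore, A. Violini, Uniqueness of solutions to the 2D compressible Navier–Stokes equations for bounded densities, arXiv:2610.18178.

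[Sc] V. Scheffer, Turbulence and Hausdorff dimension, in *Turbulence and Navier–Stokes Equations*, Lecture Notes in Math. 565, Springer, 1976.

[SX] X. Song, C. Xiong, Uniform exponential stability for finite energy weak solutions to the barotropic compressible Navier–Stokes equations with large potential external forces, arXiv:2610.35320.

[VK] V. A. Vaigant, A. V. Kazhikhov, On existence of global solutions to the two-dimensional Navier–Stokes equations for a compressible viscous fluid, *Siberian Math. J.* 36 (1995).

[WYZ] G. Wu, L. Yao, Y. Zhang, Global stability and non-vanishing vacuum states of 3D compressible Navier–Stokes equations, *SIAM J. Math. Anal.* 55 (2023).

[ZZ] Z. Zhang, R. Zi, Convergence to equilibrium for the solution of the full compressible Navier–Stokes equations, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 37 (2020).
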